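\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb R}
\newcommand{\dbar}{{\mathchar'26\mkern-12mu d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[The CLR constant in high dimensions]
{The Cwikel--Lieb--Rozenblum constant in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_d$ be the best constant in the Cwikel--Lieb--Rozenblum
inequality in $\real^d$, divided by the semiclassical constant. We
prove that $R_d\leq 1+C(\log d)^5/d$. The examples of Glaser, Grosse
and Martin give $R_d\geq 1+3/(2d)-O(d^{-2})$, so that
$R_d-1=d^{-1+o(1)}$. This determines the exponent of convergence and
confirms the value predicted by their conjecture. The proof combines a
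commutator sum rule, a semiclassical trace inequality with a negative
remainder, and an auxiliary maximization problem.
\end{abstract}
\maketitle

\section{Introduction}

\noindent The Cwikel--Lieb--Rozenblum (CLR) inequality (\cite{cw},
\cite{li}, \cite{ro}) asserts that if $d\geq3$ and
$0\leq V\in L^{d/2}(\real^d)$, then the number $N(V)$ of negative
eigenvalues of $-\Delta-V$ satisfies
\begin{equation}\label{clr}
N(V)\leq R\,c_d\int_{\real^d}V^{d/2}\,dx,\qquad
c_d=\frac{|\{k\in\real^d:|k|<1\}|}{(2\pi)^d},
\end{equation}
with $R$ depending only on $d$. We call $R_d$ the least admissible
$R$. Weyl's law gives $R_d\geq1$, and the original conjecture of Lieb
and Thirring would give $R_d=1$ for large $d$. Glaser, Grosse and
Martin \cite{ggm} disproved this by means of the potentials
\begin{equation}\label{ggmpot}
V_l(x)=\Bigl(l+\frac d2-1\Bigr)\Bigl(l+\frac d2\Bigr)
\frac{4}{(1+|x|^2)^2},\qquad l=0,1,2,\ldots,
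\end{equation}
and conjectured that this family determines $R_d$ (see \cite{fr} and
\cite{fgl}). Their examples exceed the semiclassical bound by a
relative amount of order $1/d$.

The published upper bounds are far from this prediction. Hundertmark
\cite{hu} showed that $R_d$ is bounded uniformly in $d$. To our
knowledge, the best bounds in the literature for large $d$ are those
of Hundertmark, Kunstmann, Ried and Vugalter \cite{hkrv}, as optimized
by Carvalho Corso and Ried \cite{cr}, and they remain greater than
$5$. More is known about sums of powers $\gamma>0$ of the eigenvalues.
The semiclassical constant is the best one if $\gamma\geq3/2$
(\cite{lw}), and the case $\gamma=d=1$ has recently been solved in
\cite{rs}. These results concern convex functions of the operator and
do not give sharp information on $N(V)$.

In this article we prove that
\begin{equation}\label{main}
1+\frac{3}{2d}-\frac{C}{d^2}\leq R_d\leq 1+\frac{C(\log d)^5}{d}
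\end{equation}
with an absolute constant $C$ (Theorem \ref{t2}). The first inequality
comes from (\ref{ggmpot}), and the second one is our contribution. It
requires no symmetry or regularity of $V$. Thus $R_d\to1$, and the
power of $d$ in the rate is the optimal one. We do not obtain the
exact value of $R_d$, nor do we remove the logarithmic factor.

The central step is Lemma \ref{lsum}. It compares an almost sharp
count of eigenvalues with a smooth one, and bounds the difference by
the size of a commutator with the momentum. The smooth count is
smaller than its semiclassical value by an amount which measures the
oscillation of the potential (Lemma \ref{lgt}). For an almost extremal
potential, this same amount controls the commutator (Lemmas \ref{lmax}
and \ref{lcomm}), and in high dimensions it is large enough to absorb
the error.

Section 2 carries out this argument for an operator which depends
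linearly on $V^{d/4}$ and involves only momenta of size comparable
to $1$. In Section 3 we reduce (\ref{clr}) to that situation. We end
with consequences for Lieb--Thirring constants and for the conformal
Laplacian.

\section{Eigenvalue bounds at a single momentum scale}

In this section $d$ is large, $L=\log d$ and $\nu=4/d$. The letters
$c,C$ and the constants implicit in $\lesssim$, $\asymp$ and
$O(\cdot)$ are absolute, whereas $C_d$ may depend on $d$. For a
function or an operator, $\|\cdot\|_2$ is the $L^2$ or the
Hilbert--Schmidt norm. We put
$$
p=-i\nabla,\quad \dbar k=(2\pi)^{-d}dk,\quad
\widehat W(q)=\int We^{-iq\cdot x}dx,\quad M(W)=c_d\int|W|^2dx,
$$
and identify a function of $k$ with the corresponding Fourier
multiplier. Let $A(k)=|k|^{d/2}$. Then
$\int g(A)\,\dbar k=c_d\int_0^\infty g(A)\,2A\,dA$. For two momenta
$k,k'$ we write $y=\log(A(k)/A(k'))$. We shall use the classical
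Fourier transform
\begin{equation}\label{hw}
h(y)\equiv\frac{\sinh(\nu y/2)}{\nu\sinh(y/2)}
=\int_\real w(\beta)e^{i\beta y}d\beta,\qquad
w(\beta)=\frac{\nu^{-1}\sin\pi\nu}{\cosh2\pi\beta+\cos\pi\nu}.
\end{equation}
Here $\int w=1$ and $w\asymp e^{-2\pi|\beta|}$, so
$|h|+|h'|\lesssim1$.

Let $\Sigma=\{e^{-3}\leq|k|\leq e^3\}$. Fix two smooth functions
$\zeta,\psi$ of $|k|$, independent of $d$ and with values in $[0,1]$.
We require that $\zeta$ be supported in the interior of $\Sigma$, that
$\zeta=1$ for $|\log|k||\leq2$, that $\psi=0$ for $|\log|k||\leq1$,
and that $\psi=1$ for $|\log|k||\geq2$. Define
\begin{equation}\label{defK}
\begin{gathered}
a=\zeta\,d^{-\psi}A^{-1/2},\qquad
K_\beta[W]=A^{i\beta}a\,W\,aA^{-i\beta},\\
K[W]=\int_\real w(\beta)K_\beta[W]\,d\beta .
\end{gathered}
\end{equation}
In the momentum representation these operators act on $L^2(\Sigma)$.
They are nonnegative if $W\geq0$. Our aim in this section is the next
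estimate.

\begin{theorem}\label{t1}
If $d$ is sufficiently large and $0\leq B\in L^2(\real^d)$, then the
number of eigenvalues of $K[B]$ in $[1,\infty)$ is at most
$$
\Bigl(1+\frac{CL^5}{d}\Bigr)M(B).
$$
\end{theorem}

\begin{proof}
We divide the argument into six lemmas. Denote by $\Op(W,m)$ the
operator whose kernel in the momentum representation is
$(2\pi)^{-d}\widehat W(k-k')m(k,k')$. Thus
$K[W]=\Op(W,a(k)a(k')h(y))$ and
\begin{equation}\label{hs}
\|\Op(W,m)\|_2^2=\int|\widehat W(q)|^2\int|m(k+q,k)|^2\,\dbar k\,\dbar q .
\end{equation}
The first lemma shows that $K[W]$ hardly depends on the frequencies of
$W$ which are much larger than $d^{-1/2}$.

\begin{lemma}\label{lhs}
Let $\kappa=1/(16e^6)$ and $W\in L^2(\real^d)$.
\begin{enumerate}
\item If $\Theta\geq0$ is supported in $[0,e^3]$ and
$\rho^2=(|k|^2+|k+q|^2)/2$, then
$$
\int\Theta(\rho)\,\dbar k\leq e^{-\kappa d|q|^2}\int\Theta(|k|)\,\dbar k .
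$$
\item If $m$ is supported in $\Sigma\times\Sigma$ and
$|m|^2\leq1/(A(k)A(k'))$, then $\|\Op(W,m)\|_2^2\leq6d\,M(W)$. This
applies to $K[W]$ and to $K_\beta[W]$.
\item $\|K[W]\|_2^2\lesssim
d^3c_d\int e^{-\kappa d|q|^2}|\widehat W(q)|^2\,\dbar q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t=|k+q/2|$, then $\rho^2=t^2+|q|^2/4$. For $\rho\leq e^3$ this
gives
$$
t^{d-1}dt=\Bigl(1-\frac{|q|^2}{4\rho^2}\Bigr)^{(d-2)/2}\rho^{d-1}d\rho
\leq e^{-\kappa d|q|^2}\rho^{d-1}d\rho,
$$
which proves (1). Part (2) follows from (\ref{hs}), the Schwarz
inequality and $\int_\Sigma A^{-2}\dbar k=6dc_d$. Finally,
$h(y)\leq\nu^{-1}e^{-(1-\nu)|y|/2}$, and $\nu|y|/2\leq6$ on
$\Sigma\times\Sigma$. On this set, therefore,
$$
\frac{h(y)^2}{A(k)A(k')}\lesssim\frac{d^2}{\max\{|k|,|k'|\}^{d}}
\leq d^2\rho^{-d},\qquad e^{-3}\leq\rho\leq e^3,
$$
and (3) follows from (1) and (\ref{hs}).
\end{proof}

Next we introduce the smooth count. Let
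$$
\Phi(x)=x-\log(1+x),\qquad\Psi(t)=\Phi(e^{3t/2}),\qquad
I(F)=\int_\real F(t)\,2e^{-2t}dt .
$$
Note that $\Psi\asymp\Psi'\asymp\min\{e^{3t},e^{3t/2}\}\leq e^{2t}$
and $|\Psi''|\lesssim\Psi$. Every function which we apply to $\log K$
tends to $0$ at $-\infty$, and we take it to be $0$ on the null space
of $K$. The oscillation of $B$ is measured by
\begin{equation}\label{defD}
\begin{aligned}
D(B)&=c_d\int(1-e^{-\kappa d|q|^2})|\widehat B(q)|^2\,\dbar q\\
&=\frac{c_d}2\iint|B(x)-B(x')|^2\,\mathsf g(x-x')\,dx\,dx',
\end{aligned}
\end{equation}
where $\mathsf g$ is the Gaussian density with Fourier transform
$e^{-\kappa d|q|^2}$.

\begin{lemma}\label{lgt}
If $0\leq B\in L^2(\real^d)$, then
$$
\Tr\Psi(\log K[B])\leq I(\Psi)M(B)-cD(B).
$$
\end{lemma}

\begin{proof}
Both sides are continuous in $L^2$, so we may take $B$ continuous and
compactly supported. The function $\mu\mapsto\Phi(\mu^{3/2})$ is
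convex, and $K[B]$ is an average of unitary conjugates of $aBa$. It is
therefore enough to estimate $\Tr\Phi((aBa)^{3/2})$.

We use Araki's inequality \cite{ar}: if $X,Y\geq0$, $\vartheta\geq1$,
and $f$ is continuous and increasing, with $f(0)=0$ and $f(e^t)$ convex
in $t$, then
\begin{equation}\label{araki}
\Tr f((XYX)^\vartheta)\leq\Tr f(X^\vartheta Y^\vartheta X^\vartheta).
\end{equation}
Let us work first on a large cubic torus containing the support of
$B$. There the projection $P$ onto the range of $a$ has finite rank.
Put $T=a^{-3}$ on this range and $U=B^{3/2}$. By (\ref{araki}) and
Frullani's integral for the logarithm,
\begin{align*}
\Tr\Phi((aBa)^{3/2})
&\leq\Tr(T^{-1}PUP)-\log\det(T+PUP)+\log\det T\\
&=\int_0^\infty\Tr\bigl(e^{-\tau(T+PUP)}-e^{-\tau T}
+\tau e^{-\tau T}PUP\bigr)\frac{d\tau}\tau ,
\end{align*}
where the traces on the right are over the range of $P$. Let
$g=e^{-\tau T/2}P$ and $b=1-e^{-\tau U/2}$. Apply (\ref{araki}) with
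$X=g^{1/2n}$, $Y=e^{-\tau U/2n}$, $\vartheta=n$ and $f(x)=x^2$, and
let $n\to\infty$. This gives
$\Tr e^{-\tau(T+PUP)}\leq\Tr\bigl(g(1-b)g(1-b)\bigr)$, and hence
\begin{equation}\label{heat}
\Tr\Phi((aBa)^{3/2})\leq\int_0^\infty
\bigl[\Tr g^2(\tau U-2b)+\Tr gbgb\bigr]\frac{d\tau}\tau .
\end{equation}
As the torus grows, the position space kernels of $a^2$, $g$ and $g^2$
are Riemann sums which converge locally uniformly. In particular
$B^{1/2}a^2B^{1/2}$, which has the same nonzero eigenvalues as $aBa$,
converges in Hilbert--Schmidt norm. The bracket vanishes quadratically
at $\tau=0$ and decays exponentially at infinity, uniformly in the
size of the torus. So (\ref{heat}) also holds on $\real^d$.

Now $\tau U-2b\geq0$. Moreover $g$ is supported in $\Sigma$ and
$g\leq\exp(-\tau|k|^{3d/4}/2)$. By convexity,
$g(k)g(k+q)\leq\exp(-\tau\rho^{3d/4})$. Since
$$
\Tr gbgb=\int|\widehat b(q)|^2\int g(k)g(k+q)\,\dbar k\,\dbar q,
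$$
Lemma \ref{lhs}(1) bounds the bracket in (\ref{heat}) by
$$
\Bigl(\int e^{-\tau A^{3/2}}\dbar k\Bigr)
\Bigl(\int(\tau U-1+e^{-\tau U})\,dx-\frac{D(b)}{c_d}\Bigr).
$$
After integration against $d\tau/\tau$, the first term gives
$$
\iint\Phi\bigl((B/A)^{3/2}\bigr)\,\dbar k\,dx=I(\Psi)M(B).
$$
The second one gives $-c\int_0^\infty\tau^{-7/3}D(b)\,d\tau$. Suppose
that $B(x)>B(x')$ and $1\leq\tau U(x)\leq2$. Then
$b(x)-b(x')\geq(1-B(x')/B(x))/(2e)$. Therefore
$$
\int_0^\infty\tau^{-7/3}|b(x)-b(x')|^2d\tau\gtrsim|B(x)-B(x')|^2,
$$
and the second formula in (\ref{defD}) completes the proof.
\end{proof}

We turn to the almost sharp count. Its resolution is
\begin{equation}\label{eta}
\eta=C_0L^4/d ,
\end{equation}
where $C_0\geq1$ is an absolute constant to be chosen at the end. We
assume $d$ so large that $\eta L\leq1/10$. Until $C_0$ is chosen, no
absolute constant depends on it. Put
\begin{equation}\label{defS}
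\begin{gathered}
\ell(t)=\eta\bigl(1+\log(1+e^{-t/\eta})\bigr),\qquad
S=\frac\eta\ell\,e^{-3(\ell-\eta)},\\
F_0=S+\eta\Psi,\qquad
\varphi(t)=\int_{-\infty}^t(F_0'/\eta)^{1/2}.
\end{gathered}
\end{equation}
The function $S$ increases from $0$ to $1$. With $t_-=\max\{-t,0\}$ we
have $\eta+t_-\leq\ell\leq2\eta+t_-$. Also $\ell'=-\theta$ and
$S'=\theta(3+1/\ell)S$, where $\theta=(1+e^{t/\eta})^{-1}$. It follows
that
\begin{equation}\label{Sbounds}
\begin{gathered}
S+\eta S'\lesssim\min\{1,e^{3t}\},\qquad |S''|\lesssim S'/\eta,\\
S'\asymp\eta^{-1}e^{-t/\eta}\ \ (t\geq0),\qquad
S'\asymp\eta\ell^{-2}\ \ (-2\leq t\leq0),\\
S'\lesssim\eta e^{3t}\ \ (t\leq-1).
\end{gathered}
\end{equation}
Since $S\leq\eta e^{3t}/(\eta+|t|)$ for $t\leq0$, we also have
\begin{equation}\label{IF}
c\leq I(F_0)\leq1+C\eta L .
\end{equation}

\begin{lemma}\label{lfun}
Let $\gamma_0=I(F_0)/I(\Psi)$. There is a smooth function $F$ such
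that
\begin{equation}\label{ode}
F-\tfrac12F'=F_0-\gamma_0\Psi,\qquad |F|+|F'|\lesssim\Psi,\qquad
|F''|\lesssim\Psi+S'.
\end{equation}
Moreover, if $s<t$, $\omega=t-s$ and
$\Delta\varphi=\varphi(t)-\varphi(s)$, then:
\begin{enumerate}
\item $|e^{-t}F'(t)-e^{-s}F'(s)|\lesssim\Delta\varphi$.
\item $|(F(t)-F(s))\coth(\omega/2)-F'(s)-F'(t)|\lesssim(\Delta\varphi)^2$.
\item $(\Delta\varphi)^2\lesssim
L^2\eta^{-1}\min\{1,\omega^2\}\,(F_0'(s)+F_0'(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $G=F_0-\gamma_0\Psi$ satisfies $|G|\lesssim\Psi$ and
$I(G)=0$. Define
$$
F(t)=2\int_t^\infty e^{2(t-u)}G(u)\,du
=-2\int_{-\infty}^te^{2(t-u)}G(u)\,du .
$$
The first expression for $t\geq0$ and the second one for $t\leq0$ give
$|F|\lesssim\Psi$. The rest of (\ref{ode}) follows from $F'=2F-2G$.

Put $\sigma=(S'/\eta)^{1/2}$, so that
$\varphi'\asymp\sigma+\Psi^{1/2}$. As $\Psi+\eta S'\lesssim e^{2t}$,
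we have $|(e^{-t}F')'|\lesssim e^{-t}(\Psi+S')\lesssim\varphi'$. This
proves (1).

Next, observe that
\begin{equation}\label{intpsi}
\int_s^t\Psi^{1/2}\asymp\min\{1,\omega\}\Psi(t)^{1/2}.
\end{equation}
This gives (2) when $\omega\geq1$. If $\omega\leq1$, replacing
$\coth(\omega/2)$ by $2/\omega$ produces the admissible error
$O(\omega^2\Psi(t))$. What remains is twice the difference between the
mean of $F'$ on $[s,t]$ and the average of its two end values. For any
function $g$, such a difference is at most
$\min\{\int_s^t|g'|,\,\omega\int_s^t|g''|\}$. We apply this to $S$ and
to $F'+2S=2F-2(\eta-\gamma_0)\Psi$, whose second derivative is
$O(\Psi+S')$. The resulting bound is a constant times
$$
\omega^2\Psi(t)+\min\{1,\omega/\eta\}\int_s^tS'
=\omega^2\Psi(t)+\min\{\eta,\omega\}\int_s^t\sigma^2 .
$$
Since $|(\log\sigma)'|\lesssim1/\eta$, we have
$\min\{\eta,\omega\}\max_{[s,t]}\sigma\lesssim\int_s^t\sigma$, and (2)
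follows.

Finally, $\sigma\lesssim\Psi^{1/2}$ on $(-\infty,-1]$. In view of
(\ref{intpsi}), part (3) reduces to
\begin{equation}\label{sig}
\int_{[s,t]\cap[-1,\infty)}\sigma\lesssim
L\min\{1,\omega\}(\varphi'(s)+\varphi'(t)).
\end{equation}
By (\ref{Sbounds}) the left side is always $O(L)$. There are three
cases.

If $s\geq0$, the left side is $O(\min\{\omega,\eta\}\sigma(s))$.

If $s<-2$, either it vanishes, or $\omega\geq1$ and
$\varphi'(t)\gtrsim1$.

If $-2\leq s<0$, then $\varphi'(s)\gtrsim1/\ell(s)$, which suffices
when $\omega\geq\ell(s)/2$. When $\omega<\ell(s)/2$, we have
$\ell\geq\ell(s)/2$ on $[s,t]$, and the left side is
$O(\omega/\ell(s))$.
\end{proof}

Write $f_0(\mu)=F_0(\log\mu)$ and consider the maximization problem
\begin{equation}\label{max}
R_*=\sup\Bigl\{\frac{J(B)}{M(B)}:0\leq B\in L^2\setminus\{0\}\Bigr\},
\qquad J(B)=\Tr f_0(K[B]).
\end{equation}
Since $F_0\lesssim\Psi$, Lemma \ref{lgt} gives $R_*\lesssim1$. We are
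going to show that $R_*\leq1+C\eta L$, so we may assume $R_*\geq1$. We
do not need the supremum to be attained: an approximate
Euler--Lagrange equation is enough.

\begin{lemma}\label{lmax}
There is a nonzero smooth $B\geq0$, with $B\in L^1\cap H^2$, such that
$W=|\nabla B|^2/B$ (taken as $0$ where $B=0$) belongs to $L^2$ and
\begin{gather}
J(B)\geq(R_*-1/d)M(B),\label{near}\\
E+\Tr\bigl(f_0'(K[B])K[W]\bigr)\lesssim Q,\label{EQ}
\end{gather}
where $E=c_d\int|\nabla B|^2$ and $Q=(L/d)D(B)+d^{-4}M(B)$.
\end{lemma}

\begin{proof}
By (\ref{Sbounds}), $f_0'$ is Lipschitz on $[0,\infty)$, vanishes
quadratically at $0$, and satisfies $0\leq f_0'(\mu)\lesssim d\mu$.
For $0\leq B\in L^2$ define $\mathcal TB\in L^2$ by
\begin{equation}\label{defT}
2R_*c_d\int Z\,\mathcal TB\,dx=\Tr\bigl(f_0'(K[B])K[Z]\bigr),
\qquad Z\in L^2(\real^d).
\end{equation}
The right side is the derivative of $J$ at $B$ in any admissible
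direction $Z$. Clearly $\mathcal TB\geq0$, and its Fourier transform
is supported in $|q|\leq2e^3$. It is integrable, because $f_0'(K[B])$
is of trace class and $K[Z]\leq\|a\|_\infty^2$ for $0\leq Z\leq1$. A
Lipschitz function of a self-adjoint operator is Lipschitz for the
Hilbert--Schmidt norm. Hence $\mathcal T$ is Lipschitz in $L^2$, with
a constant $C_d$, and $\mathcal T0=0$.

Given $\varepsilon>0$, take $B_1\neq0$ with
$J(B_1)\geq(R_*-\varepsilon)M(B_1)$ and set $B=\mathcal TB_1$. For
$0\leq t\leq1$,
\begin{align*}
0&\geq(J-R_*M)(B_1+t(B-B_1))\\
&\geq-\varepsilon M(B_1)+(2R_*t-C_dt^2)M(B-B_1).
\end{align*}
Choosing $t$ small, depending on $d$, we get
\begin{equation}\label{EL}
\|B-B_1\|_2+\|\mathcal TB-B\|_2\leq C_d\sqrt\varepsilon\,\|B_1\|_2 .
\end{equation}
For small $\varepsilon$ this implies $M(B)\asymp M(B_1)$ and
(\ref{near}).

Let $B_>$ be the part of $B$ with frequencies
$|q|^2>10L/(\kappa d)$. Apply (\ref{defT}) to $B_1$ with $Z=B_>$. By
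Lemma \ref{lhs},
$$
M(B_>)\lesssim d\,\|K[B_1]\|_2\|K[B_>]\|_2
\lesssim d\,\bigl(dM(B)\bigr)^{1/2}\bigl(d^{-7}M(B_>)\bigr)^{1/2}.
$$
So $M(B_>)\lesssim d^{-4}M(B)$. The frequencies of $B_>$ are at most
$2e^3$, and the remaining frequencies of $B$ satisfy
$|q|^2\lesssim(L/d)(1-e^{-\kappa d|q|^2})$. Consequently
$E\lesssim Q$.

For $\delta>0$, an integration by parts gives
$$
\int\frac{|\nabla B|^4}{(B+\delta)^2}
=\int\frac{\operatorname{div}(|\nabla B|^2\nabla B)}{B+\delta}
\leq C_d\Bigl\|\frac{|\nabla B|^2}{B+\delta}\Bigr\|_2\|\nabla^2B\|_2 .
$$
Letting $\delta\to0$ we obtain the known estimate
$\|W\|_2\leq C_d\|\nabla^2B\|_2$ (see \cite{lv}), and so
$\|W\|_2\leq C_d\|B\|_2$. Now (\ref{defT}) and (\ref{EL}) yield
$$
\Tr\bigl(f_0'(K[B])K[W]\bigr)=2R_*c_d\int W\,\mathcal TB
\leq2R_*E+C_d\sqrt\varepsilon\,M(B).
$$
For $\varepsilon$ small enough, this proves (\ref{EQ}).
\end{proof}

From now on $B$ is the function just constructed, $K=K[B]$ and
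$M=M(B)$. Let $(v_i)$ be an orthonormal basis of $L^2(\Sigma)$ with
$Kv_i=\mu_iv_i$. Put $t_i=\log\mu_i$, $\varphi_i=\varphi(t_i)$ and
$X_{ij}=\langle v_i,Xv_j\rangle$. For a vector of operators
$X=(X_1,\ldots,X_d)$ we write $\|X\|_2^2=\sum_l\|X_l\|_2^2$.

\begin{lemma}\label{lcomm}
If exactly one of $\mu_i,\mu_j$ is zero, then $p_{ij}=0$. Moreover
$$
\mathcal N\equiv\|[p,\varphi(\log K)]\|_2^2
=\sum_{i,j}(\varphi_i-\varphi_j)^2|p_{ij}|^2\lesssim\frac{L^2}\eta\,Q .
$$
\end{lemma}

\begin{proof}
Define $\Gamma:L^2(\Sigma)\to L^2(\real^d\times\real)$ by
$$
(\Gamma v)(x,\beta)=\sqrt{w(\beta)B(x)}\,(aA^{-i\beta}v)(x),
$$
and let $\Gamma_l=-i(\partial_lB/B)\Gamma$. Recall that $\nabla B=0$
where $B=0$. Then
$$
K=\Gamma^*\Gamma,\qquad[p_l,K]=\Gamma^*\Gamma_l,\qquad
\sum_l\Gamma_l^*\Gamma_l=K[W].
$$
In particular
$(\mu_i-\mu_j)(p_l)_{ji}=\langle\Gamma v_j,\Gamma_lv_i\rangle$. This
vanishes if $\mu_j=0$, which proves the first assertion. The vectors
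$\mu_j^{-1/2}\Gamma v_j$ with $\mu_j>0$ are orthonormal, so Bessel's
inequality gives
$$
\sum_{j:\,\mu_j>0}\frac{(\mu_i-\mu_j)^2}{\mu_j}|p_{ij}|^2
\leq\langle v_i,K[W]v_i\rangle .
$$
Since $(t_i-t_j)^2\leq(\mu_i-\mu_j)^2/(\mu_i\mu_j)$ and
$F_0'(t_i)=\mu_if_0'(\mu_i)$, Lemma \ref{lfun}(3) implies
$\mathcal N\lesssim L^2\eta^{-1}\Tr(f_0'(K)K[W])$. It only remains to
use (\ref{EQ}).
\end{proof}

We can now compare the two counts.

\begin{lemma}\label{lsum}
$$
\bigl|J(B)-\gamma_0\Tr\Psi(\log K)\bigr|
\lesssim\mathcal N+(d\,\mathcal NE)^{1/2}+\frac Ld\,M .
$$
\end{lemma}

\begin{proof}
Let $f(\mu)=F(\log\mu)$, with $F$ as in Lemma \ref{lfun}. Then
$f\in C^2[0,\infty)$ and $|f'(\mu)|\lesssim\mu$. By (\ref{ode}), the
quantity to be estimated is $\Tr f(K)-\frac12\Tr F'(\log K)$. By Lemma
\ref{lgt},
\begin{equation}\label{trF}
\Tr\bigl(K|f'|(K)\bigr)=\Tr|F'|(\log K)\lesssim M .
\end{equation}

For small $\xi\in\real^d$, let $K(\xi)$ be obtained from $K$ by
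replacing $k,k'$ with $k+\xi,k'+\xi$ in its kernel. This is a unitary
conjugation, and it does not affect the factor $\widehat B(k-k')$. We
have
\begin{equation}\label{gauge}
\Tr\bigl(p_lf(K(\xi))\bigr)=\Tr\bigl(p_lf(K)\bigr)-\xi_l\Tr f(K).
\end{equation}
As $B\in L^1$, the corresponding factor $\Gamma(\xi)$ is
differentiable in Hilbert--Schmidt norm. Hence $K(\xi)$ is
differentiable in trace norm. The same is true of $f(K(\xi))$, by
Duhamel's formula, since on bounded sets $f$ agrees with a function
whose derivative has an integrable Fourier transform. Differentiate
(\ref{gauge}) with respect to $\xi_l$ at $\xi=0$ and sum over $l$. The
result is
\begin{equation}\label{sumrule}
d\,\Tr f(K)=-\sum_{i,j}f_{ij}\;p_{ji}\cdot\dot K_{ij},\qquad
f_{ij}=\frac{f(\mu_i)-f(\mu_j)}{\mu_i-\mu_j},
\end{equation}
where $\dot K=\nabla_\xi K(0)$, and $f_{ij}=f'(\mu_i)$ if
$\mu_i=\mu_j$. Only pairs with $\mu_i,\mu_j>0$ contribute. All the
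series converge absolutely, because
\begin{equation}\label{fp}
\sum_{i,j}|f_{ij}|^2|p_{ij}|^2\lesssim\|K\|_2^2\lesssim dM .
\end{equation}

Let us compute $\dot K$. Put $Y=k/|k|^2$ and $Z=Y+\nu L\nabla\psi$.
For $k,k'\in\Sigma$,
\begin{equation}\label{lip}
|Y(k)-Y(k')|+|Z(k)-Z(k')|\lesssim|k-k'|,\qquad k\cdot Z=1+O(L/d).
\end{equation}
Furthermore,
$$
\nabla a=-\frac d4Za+\frac1dA^{-1/2}\nabla\zeta,\qquad
(\nabla_k+\nabla_{k'})y=\frac d2\bigl(Y(k)-Y(k')\bigr).
$$
Therefore
$$
\dot K=-\frac d4(ZK+KZ)+\frac d2[Y,K^\sharp]+X,\qquad
K^\sharp=\Op\bigl(B,a(k)a(k')h'(y)\bigr),
$$
where $X$ collects the terms containing $\nabla\zeta$. By (\ref{hs}),
Lemma \ref{lhs}(2) and (\ref{lip}),
\begin{equation}\label{sharp}
\|X\|_2^2\lesssim M/d,\qquad
\|[Y,K^\sharp]\|_2^2\lesssim\|[p,K^\sharp]\|_2^2\lesssim dE .
\end{equation}
Thus (\ref{sumrule}) becomes
$\Tr f(K)=\frac14T_1-\frac12T_2-\frac1dT_3$, with
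\begin{gather*}
T_1=\sum f_{ij}(\mu_i+\mu_j)\,p_{ji}\cdot Z_{ij},\\
T_2=\sum f_{ij}\,p_{ji}\cdot[Y,K^\sharp]_{ij},\qquad
T_3=\sum f_{ij}\,p_{ji}\cdot X_{ij}.
\end{gather*}
From (\ref{fp}) and (\ref{sharp}) we get $|T_3|\lesssim M$.

Consider $T_1$. By Lemma \ref{lfun}(2),
$$
f_{ij}(\mu_i+\mu_j)=F'(t_i)+F'(t_j)+O\bigl((\varphi_i-\varphi_j)^2\bigr).
$$
Comparing kernels in the momentum representation, (\ref{lip}) gives
$\|[Z,\varphi(\log K)]\|_2^2\lesssim\mathcal N$. By the Schwarz
inequality, (\ref{lip}) and (\ref{trF}),
\begin{equation}\label{T1}
\begin{aligned}
T_1&=2\Tr\bigl(F'(\log K)\,p\cdot Z\bigr)+O(\mathcal N)\\
&=2\Tr F'(\log K)+O(\mathcal N+LM/d).
\end{aligned}
\end{equation}

Consider now $T_2$. Since $f_{ij}$ is a mean of $f'$ between $\mu_i$
and $\mu_j$, Lemma \ref{lfun}(1) gives
$$
f_{ij}=\tfrac12\bigl(f'(\mu_i)+f'(\mu_j)\bigr)+O(|\varphi_i-\varphi_j|),
\qquad\|[p,f'(K)]\|_2^2\lesssim\mathcal N .
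$$
Hence $T_2=\Tr(f'(K)K^\flat)+O((d\mathcal NE)^{1/2})$, where the
kernel of $K^\flat$ is that of $K^\sharp$ multiplied by
$$
\frac{k+k'}2\cdot\bigl(Y(k)-Y(k')\bigr)
=-\frac{\sinh\nu y}2
-\frac{|k-k'|^2}4\Bigl(\frac1{|k|^2}-\frac1{|k'|^2}\Bigr).
$$
The last term is $O(|k-k'|^2)$. Its contribution to the trace is
therefore at most
$C\|[p,f'(K)]\|_2\|[p,K^\sharp]\|_2\lesssim(d\mathcal NE)^{1/2}$.

For the other term put $z(\beta)=i\beta w(\beta)$. This function is
analytic in $|\operatorname{Im}\beta|\leq1/4$, where it is
$O((1+|\beta|)e^{-2\pi|\beta|})$. Shifting the contour in the
derivative of (\ref{hw}), we find
$$
h'(y)\sinh\nu y=\int w_1(\beta)e^{i\beta y}d\beta,\qquad
w_1(\beta)=\frac{z(\beta+i\nu)-z(\beta-i\nu)}2 ,
$$
and $|w_1|\lesssim\nu(1+|\beta|)w$ by Cauchy's estimate. As
$K_\beta[B]\geq0$, the contribution of this term is at most
$$
C\nu\int(1+|\beta|)\,w(\beta)\Tr\bigl(|f'|(K)K_\beta[B]\bigr)d\beta .
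$$
The range $|\beta|\leq L$ gives $O(LM/d)$, by (\ref{defK}) and
(\ref{trF}). In the range $|\beta|>L$ we bound the trace by
$C\|K\|_2\|K_\beta[B]\|_2\lesssim dM$, and obtain $O(Ld^{-2\pi}M)$.
Thus $|T_2|\lesssim(d\mathcal NE)^{1/2}+LM/d$. Together with
(\ref{T1}) and the bound for $T_3$, this proves the lemma.
\end{proof}

Let us collect the estimates. By (\ref{eta}), (\ref{EQ}) and Lemma
\ref{lcomm},
$$
\mathcal N+(d\,\mathcal NE)^{1/2}
\lesssim\Bigl(\frac{L^2}\eta+L\sqrt{\frac d\eta}\Bigr)Q
\lesssim\frac{d\,Q}{\sqrt{C_0}\,L}
\leq\frac{D(B)}{\sqrt{C_0}}+\frac M{d^3}.
$$
Then (\ref{near}) and Lemmas \ref{lsum} and \ref{lgt} give
$$
\Bigl(R_*-\frac1d\Bigr)M\leq I(F_0)M
-\Bigl(c\gamma_0-\frac C{\sqrt{C_0}}\Bigr)D(B)+\frac{CL}d\,M .
$$
By (\ref{IF}), $\gamma_0\gtrsim1$. We can therefore fix $C_0$ so that
$c\gamma_0\geq C/\sqrt{C_0}$, and then $R_*\leq1+C\eta L$.

Finally, let $0\leq B\in L^2$ be arbitrary, and let $n$ be the number
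of eigenvalues of $K[B]$ in $[1,\infty)$. Since $S(\eta L)\geq1-2/d$,
$$
(1-2/d)\,n\leq J(e^{\eta L}B)\leq R_*e^{2\eta L}M(B).
$$
As $\eta L=C_0L^5/d$, Theorem \ref{t1} is proved.
\end{proof}

\begin{remark}
Identity (\ref{sumrule}) is a version of the Thomas--Reiche--Kuhn sum
rule. Harrell and Stubbe \cite{hs} developed such identities into a
method for eigenvalue inequalities, and Stubbe \cite{st} used them to
obtain sharp Lieb--Thirring inequalities for $\gamma\geq2$. In that
range the remainder has a favorable sign. For a step function it has
no sign, and here it is absorbed by the term $-cD(B)$ of Lemma
\ref{lgt}. The use of heat traces in that lemma goes back to Lieb
\cite{li}.
\end{remark}

\section{The CLR constant for arbitrary potentials}

We return to (\ref{clr}). Two facts connect it with the previous
section. First, the function $x^\nu$ is operator concave, which allows
us to linearize $V=B^\nu$ about $|p|^2=A^\nu$. Second, the resulting
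operator can be split into momentum scales at a relative cost of order
$L/d$. This splitting is in the spirit of Cwikel's decomposition
\cite{cw}.

\begin{theorem}\label{t2}
There is an absolute constant $C$ such that, for every $d\geq3$ and
every $0\leq V\in L^{d/2}(\real^d)$,
\begin{equation}\label{upper}
N(V)\leq\Bigl(1+\frac{C(\log d)^5}d\Bigr)c_d\int_{\real^d}V^{d/2}\,dx .
\end{equation}
Moreover $R_d\geq1+3/(2d)-C/d^2$. In particular
$$
\lim_{d\to\infty}\frac{\log(R_d-1)}{\log d}=-1 .
$$
\end{theorem}

\begin{proof}
Since $R_d$ is finite, we may assume that $d$ is large. By monotone
convergence we may also assume that $V$ is bounded and compactly
supported. Put $B=V^{d/4}$, so that $M(B)=c_d\int V^{d/2}$.

Let $\mathcal D$ consist of the functions whose Fourier transform is
bounded and has compact support in $\real^d\setminus\{0\}$. This space
is dense in $H^1$. For $v\in\mathcal D$ and bounded $W\geq0$, define
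\begin{equation}\label{form}
\mathfrak b_W(v)=\int_\real w(\beta)\int_{\real^d}
W\,|A^{-1/2-i\beta}v|^2\,dx\,d\beta .
\end{equation}
For $W\in L^2$, this is the quadratic form of
$\Op(W,(A(k)A(k'))^{-1/2}h(y))$. We claim that
\begin{equation}\label{lin}
\int(|\nabla u|^2-V|u|^2)\geq\nu\bigl(\|v\|_2^2-\mathfrak b_B(v)\bigr),
\qquad u\in\mathcal D,\quad v=|p|u .
\end{equation}
To see this, let $dm(s)=\pi^{-1}\sin(\pi\nu)s^\nu ds$ on $(0,\infty)$.
Then $x^\nu=\int(s^{-1}-(x+s)^{-1})\,dm(s)$. Hence the left side of
(\ref{lin}) equals
$$
\int\bigl\langle u,\bigl((B+s)^{-1}-(A+s)^{-1}\bigr)u\bigr\rangle\,dm(s).
$$
With $u_s=(A+s)^{-1}u$ we have
$$
\langle u,(B+s)^{-1}u\rangle\geq2\langle u,u_s\rangle
-\langle u_s,(B+s)u_s\rangle .
$$
So the integrand is at least $\langle u_s,(A-B)u_s\rangle$. Finally,
writing $A=A(k)$ and $A'=A(k')$,
$$
\int\frac{dm(s)}{(A+s)(A'+s)}=\frac{A^\nu-A'^\nu}{A-A'}
=\nu|k||k'|\,\frac{h(y)}{\sqrt{AA'}} .
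$$
This formula, used for general $k,k'$ in the term with $B$ and for
$k=k'$ in the term with $A$, gives (\ref{lin}). By the min-max
principle, there is then a subspace of $\mathcal D$ of dimension
$N(V)$ on which
\begin{equation}\label{sub}
\mathfrak b_B(v)>\|v\|_2^2\qquad(v\neq0).
\end{equation}

Now we separate the scales. Given $y_0\in[0,d)$, put $y_j=y_0+jd$ and
$I_j=[y_j-d/2,y_j+d/2)$ for $j\in\mathbb Z$. Let $P_j$ be the
projection onto the momenta with $\log A\in I_j$. At the points where
$B(x)>0$, let $\delta_j(x)$ be the distance from $\log B(x)$ to $I_j$.
Let $n(x)\in\{1,2\}$ be the number of indices $j$ with
$\delta_j(x)\leq4L$, and set
$$
\pi_j=\frac{1-4d^{-2}}{n}\quad\mbox{if }\delta_j\leq4L,\qquad
\pi_j=e^{-\delta_j/2}\quad\mbox{if }\delta_j>4L .
$$
The weights of the second kind add up to at most $4d^{-2}$, so
$\sum_j\pi_j\leq1$. The Schwarz inequality, applied pointwise in
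(\ref{form}), gives
\begin{equation}\label{split}
\mathfrak b_B(v)\leq\sum_j\mathfrak b_{B/\pi_j}(P_jv).
\end{equation}
We write
$$
B/\pi_j=(1-4d^{-2})^{-1}B_j+W_j^-+W_j^+,\qquad
B_j=nB\,\mathbf 1_{\{\delta_j\leq4L\}} .
$$
Here $W_j^-$ and $W_j^+$ are the parts of $B/\pi_j$ where
$\delta_j>4L$ and $\log B$ lies below or above $I_j$, respectively.
All these functions are taken to be $0$ where $B=0$.

Since $W_j^-\leq d^{-2}e^{\inf I_j}$, we have
$\mathfrak b_{W_j^-}(P_jv)\leq d^{-2}\|P_jv\|_2^2$. The nonnegative
form $\sum_j\mathfrak b_{W_j^+}(P_jv)$ has trace
\begin{align*}
\sum_j\int W_j^+dx\int_{\log A\in I_j}\frac{\dbar k}A
&\leq2c_d\sum_je^{\sup I_j}\int W_j^+dx\\
&\leq2c_d\int B^2\sum_{\delta_j>4L}e^{-\delta_j/2}dx\leq\frac{8M(B)}{d^2}.
\end{align*}
It is therefore bounded by $\|v\|_2^2/d$ on a subspace of codimension
at most $8M(B)/d$. From (\ref{sub}) and (\ref{split}) we conclude that
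$$
\sum_j\mathfrak b_{B_j}(P_jv)>(1-2/d)\|v\|_2^2
$$
for all nonzero $v$ in a subspace of dimension at least
$N(V)-8M(B)/d$.

The form on the left is an orthogonal sum. In its $j$-th term, dilate
by the factor $r_j=e^{2y_j/d}$. This replaces $B_j$ by
$\widetilde B_j(x)=r_j^{-d/2}B_j(x/r_j)$, for which
$M(\widetilde B_j)=M(B_j)$. It replaces $P_j$ by the projection onto
$e^{-1}\leq|k|<e$, where $a=A^{-1/2}$. Thus the $j$-th term is
unitarily equivalent to a compression of $K[\widetilde B_j]$. Theorem
\ref{t1}, applied to $\widetilde B_j/(1-2/d)$, yields
$$
N(V)\leq\frac{8M(B)}d+\Bigl(1+\frac{CL^5}d\Bigr)\sum_jM(B_j).
$$
Now $\sum_jM(B_j)=c_d\int n^3B^2$. For each $x$, the proportion of
$y_0\in[0,d)$ for which $n(x)=2$ is $8L/d$. Hence some choice of $y_0$
gives $\sum_jM(B_j)\leq(1+56L/d)M(B)$, and (\ref{upper}) follows.

For the lower bound we recall the computation of \cite{ggm}.
Stereographic projection turns $-\Delta-V_l$ into the operator
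$-\Delta_{\mathbb S^d}-l(l+d-1)$. So, for every $\varepsilon>0$,
$N((1+\varepsilon)V_l)$ is at least the dimension
$(2l+d)(l+d-1)!/(d!\,l!)$ of the space of spherical harmonics of
degree at most $l$. With $x=l+d/2$ we have
$c_d\int V_l^{d/2}=2(x(x-1))^{d/2}/d!$. Therefore
$$
R_d\geq\Bigl(1-\frac1x\Bigr)^{-d/2}\,
\prod_{j=1}^{d-1}\Bigl(1-\frac{(j-d/2)^2}{x^2}\Bigr)^{1/2}.
$$
Choose $l$ so that $x=d^2/6+O(1)$. The logarithm of the right side is
then
$$
\frac d{2x}-\frac{d(d-1)(d-2)}{24x^2}+O(d^{-3})=\frac3{2d}+O(d^{-2}),
$$
which completes the proof.
\end{proof}

\begin{remark}
The logarithms in (\ref{upper}) have several sources: the tail of $S$,
Lemma \ref{lfun}(3), and the frequency cutoff in Lemma \ref{lmax}. We
have not optimized the exponent $5$ or the constant $C$, and we claim
no improvement on the bounds of \cite{li}, \cite{hkrv} and \cite{cr}
in low dimensions.
\end{remark}

\medskip

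{\bf Final remark on related eigenvalue problems.}

Theorem \ref{t2} applies at once to other sharp constants. One of them
is the coefficient in the Weyl law for the conformal eigenvalues of
the sphere, studied by Humbert, Petrides and Premoselli \cite{hpp}. It
is given by
$$
\Lambda_\infty(\mathbb S^d)=\inf_{j\geq1}\ \inf_g\
j^{-2/d}\lambda_j(g)\operatorname{Vol}(g)^{2/d},
$$
where $g$ runs over the conformal class of the round metric and
$\lambda_j(g)$ is the $j$-th eigenvalue of its conformal Laplacian.

\begin{theorem}\label{t3}
There is an absolute constant $C$ such that, for every $d\geq3$:
\begin{enumerate}
\item If $\gamma>0$ and $0\leq V\in L^{\gamma+d/2}(\real^d)$, then
$$
\Tr(-\Delta-V)_-^\gamma\leq\Bigl(1+\frac{C(\log d)^5}d\Bigr)
\iint(|k|^2-V(x))_-^\gamma\,\dbar k\,dx .
$$
\item $\displaystyle 1-\frac{C(\log d)^5}{d^2}\leq
c_d^{2/d}\Lambda_\infty(\mathbb S^d)\leq1-\frac3{d^2}+\frac C{d^3}$.
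\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is the argument of Aizenman and Lieb \cite{al}: apply
(\ref{upper}) to $(V-s)_+$ and integrate against
$\gamma s^{\gamma-1}ds$. For (2), write $g=V\,dx^2$ in stereographic
coordinates, so that $\operatorname{Vol}(g)=\int V^{d/2}$. By
conformal covariance, $N(\lambda V)\geq j$ whenever
$\lambda>\lambda_j(g)$. The lower bound then follows from
(\ref{upper}). The upper bound is given by the round metric and the
last computation in the proof of Theorem \ref{t2}.
\end{proof}

\end{document}
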